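\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Remk}[Thm]{Remark}

\newcommand{\gin}{\mathrm{gin}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\AF}{\mathbb{A}}

\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks
\title[Fr\"{o}berg sequences and generic forms]
      {Fr\"{o}berg sequences and generic forms below twice the initial degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Fr\"{o}berg's conjecture in all degrees less than twice the least degree of a generator, for any number of generic forms in any number of variables over an infinite field of arbitrary characteristic. In particular, the whole conjecture holds for $r\ge 2^{n-1}$ forms of equal degree in $n$ variables. The proof rests on a bound for the dimension of the rank loci of catalecticant matrices. In characteristic zero it follows that, in the same range of degrees, the generic initial ideal has the Betti numbers of the almost reverse lexicographic ideal attached to the Fr\"{o}berg sequence.
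\end{abstract}

\maketitle

\section{\sc Introduction}

Macaulay's theorem describes the Hilbert functions of all homogeneous ideals in a polynomial ring $R=k[x_1,\ldots,x_n]$. Much less is known when the degrees of the generators are prescribed. Let $k$ be an infinite field. For a power series $P$ with integer coefficients, let $|P|$ be obtained by replacing the first nonpositive coefficient and all later ones by zero. In 1985, Fr\"{o}berg \cite{Fr} proposed the following formula.

\begin{Conj}[Fr\"{o}berg]\label{Conj:Fr}
Let $I\subset R$ be generated by generic forms of positive degrees $d_1,\ldots,d_r$. Then
\[
   \sum_{i\ge 0} H(R/I,i)z^i=\left|\frac{(1-z^{d_1})\cdots(1-z^{d_r})}{(1-z)^n}\right|.
\]
\end{Conj}

The coefficients on the right form the \emph{Fr\"{o}berg sequence} $|n;d_1,\ldots,d_r|$. The conjecture is known for $r\le n$, for $n=2$ \cite{Fr}, for $n=3$ \cite{An}, and for $r=n+1$ in characteristic zero \cite{St,Wa}. For $n=4$ in characteristic zero, Wang \cite{Wn} has verified further cases, including all equal degrees $d\le 9$.

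Another line of work treats one degree at a time. Suppose that all the forms have degree $d$, and put $N(s)=\dim_k R_s$. Hochster and Laksov \cite{HL} settled degree $d+1$. Criteria for degree $d+e$ were given by Aubry \cite{Au} and by Migliore and Mir\'{o}-Roig \cite{MM}. Nenashev \cite{Ne} obtained the expected value in characteristic zero whenever $r$ differs from $N(d+e)/N(e)$ by at least $N(e)$; see \cite{BC} for generalizations. The closest earlier work is that of Boij, Dannetun and Lundqvist \cite{BDL}. They settled degree $d+2$ for $d>2$, and all degrees up to $2d-1$ when $n$ is sufficiently large in terms of $d$. Their criterion for degree $d+e$ requires $N(d+e)\ge N(e)^2$, which fails for fixed $n\ge2$ when $d$ is large and $e$ is comparable to $d$.

Almost reverse lexicographic ideals give a monomial model for the conjecture. Park \cite{Pa} and Pardue \cite{Pr} characterized their Hilbert functions and showed that every Fr\"{o}berg sequence occurs. These ideals usually have many more than $r$ generators. Moreno-Soc\'{\i}as \cite{MS} conjectured that they are the initial ideals of generic ideals, and this would imply Conjecture \ref{Conj:Fr} \cite{Pr}; see \cite{KY} for recent work. We show that, in an explicit range, the Fr\"{o}berg sequence is realized by the generic forms themselves.

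\begin{Thm}\label{Thm:Main}
Let $k$ be an infinite field, and let $I\subset R$ be generated by generic forms of positive degrees $d_1,\ldots,d_r$. For every $D<2\min_i d_i$,
\[
   H(R/I,D)=\max\Bigl\{0,\ N(D)-\sum_{i=1}^r N(D-d_i)\Bigr\},
\]
where $N(s)=0$ for $s<0$. Thus Conjecture \ref{Conj:Fr} holds in all these degrees.
\end{Thm}

There is no restriction on $n$, $r$, the degrees or the characteristic. For forms of equal degree $d$, this is the entire range before the Koszul relations appear, and it gives the whole conjecture for every $d$ as soon as $r\ge 2^{n-1}$. We do not prove the conjecture in general in degrees $D\ge 2\min_i d_i$; see Remark \ref{Remk:Limit}.

As in \cite{HL,Au,BDL}, we estimate the dimension of an incidence variety. Those papers parametrize relations among the forms. We parametrize linear functionals vanishing on $I_D$, and stratify them by the ranks of their catalecticant matrices.

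In Section 2, we prove a lower bound of Brunn--Minkowski type for the dimension of a product of two spaces of forms. In Section 3, we use it to bound the dimension of catalecticant rank loci. In the last section, we deduce Theorem \ref{Thm:Main} and compare the generic initial ideal with the almost reverse lexicographic ideal.

\section{\sc Products of Spaces of Forms}

In this section $k$ is any field and $m=n-1$, so that $N(s)=\binom{s+m}{m}$.

\begin{Defn}
The \emph{density} of a subspace $A\subset R_e$ is $\dim A/N(e)$. The density of a set of monomials is that of its span. For a real number $f>0$, an integer $d\ge 0$ and $0\le a\le 1$, we put
\[
   \mu_{f,d}(a)=\frac{(f+d)a}{f+da}.
\]
\end{Defn}

We have $a\le\mu_{f,d}(a)\le 1$. This function is nondecreasing in $a$ and in $d$, and nonincreasing in $f$.

For subspaces $A\subset R_e$ and $B\subset R_d$, let $AB$ be the span of the products. For sets of monomials, $AB$ is the set of products. A set $A$ of monomials of one degree is \emph{strongly stable} if $x_jM\in A$ implies $x_iM\in A$ for $i<j$. The first lemma is a standard compression argument (cf.\ \cite{GG}).

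\begin{Lem}\label{Lem:Compress}
For subspaces $A\subset R_e$ and $B\subset R_d$, there are strongly stable sets $A'$ and $B'$ of monomials of degrees $e$ and $d$ with $|A'|=\dim A$, $|B'|=\dim B$ and $|A'B'|\le\dim AB$.
\end{Lem}
\begin{proof}
Passing to leading monomials, we may assume that $A$ and $B$ are sets of monomials. Fix $i<j$, and partition the monomials of each degree into classes $\{Mx_i^{s-t}x_j^t \mid 0\le t\le s\}$, where $M$ involves neither $x_i$ nor $x_j$. In each class, replace the part of $A$ by the initial segment $t=0,1,\ldots$ of the same size, and do the same for $B$.

Two parts of sizes $p,q\ge1$ have at least $p+q-1$ products, all in one class. After the replacement their products form an initial segment of size exactly $p+q-1$. Since initial segments are nested, $|AB|$ does not increase. Each nontrivial replacement lowers the sum of $\sum_i i\alpha_i$ over the monomials $x^\alpha$ of the two sets. So the process ends with strongly stable sets.
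\end{proof}

The next two lemmas contain the computations needed for the induction. In both, $e,m,d\ge1$ are integers, $0<a\le 1$, and
\[
   f=e+m-1\ge2,\qquad G=e+m+d,\qquad w=f(1-a)/a.
\]

\begin{Lem}\label{Lem:Numeric}
Suppose that $(e+m)a=ma_0+ea_1$ with $a_0,a_1\in[0,1]$. Give the index $0$ the weight $m$ and the index $1$ the weight $e$, and call an index $i$ \emph{sparse} if $\mu_{f-1,1}(a_i)\le a$. Assume that either
\begin{enumerate}
\item $w\le1$ and an index of weight $\max\{e,m\}$ is sparse, or
\item $w>1$ and an index of weight $\min\{e,m\}$ is sparse.
\end{enumerate}
Put $\mu=\mu_{f,d}(a)$, $\mu_i=\mu_{f-1,d}(a_i)$ for $i=0,1$, and $\mu_2=\mu_{f,d-1}(a)$. Then
\[
   \Delta:=(m+d)\mu_0+(e+d)\mu_1-\frac{d\mu_0\mu_1}{\mu_2}-G\mu\ \ge\ 0 .
\]
\end{Lem}
\begin{proof}
We first find a formula for $\Delta$. Suppose that $a_0,a_1>0$, and put
\[
   K=f+d,\qquad w_i=(f-1)(1-a_i)/a_i,\qquad \lambda_i=w+1-w_i .
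\]
Then $G=K+1$ and
\[
   \mu=\frac{K}{K+w},\qquad \mu_i=\frac{K-1}{K-1+w_i},\qquad \mu_2=\frac{K-1}{K-1+w}.
\]
Hence $\Delta=\mu_0\mu_1\Phi(K)/(K-1)$, where
\begin{align*}
   \Phi(K)={}&K^2-1+mw_1+ew_0+(K-f)(w_0+w_1-w)\\
     &-\frac{(K+1)K(K-1+w_0)(K-1+w_1)}{(K-1)(K+w)}.
\end{align*}
Regard $K$ as a variable. The polynomial part of the last fraction is $K^2+(w_0+w_1-w)K$ plus a constant. Taking residues at $K=1$ and $K=-w$, we obtain
\[
   \Phi(K)=\text{constant}-\frac1{1+w}\left(\frac{2w_0w_1}{K-1}-\frac{w(w-1)\lambda_0\lambda_1}{K+w}\right).
\]
Moreover $\Phi(f)=0$, because for $d=0$ the expression $\Delta$ equals $ma_0+ea_1-(e+m)a=0$. Therefore
\[
   \Phi(K)=\frac d{1+w}\left(\frac{2w_0w_1}{(f-1)(K-1)}-\frac{w(w-1)\lambda_0\lambda_1}{(f+w)(K+w)}\right).
\]
Now put $t_i=fa_i/a-(f-1)$. Then
\[
   a_i=\frac{f-1+t_i}{f+w},\qquad
   w_i=\frac{(f-1)(w+1-t_i)}{f-1+t_i},\qquad
   \lambda_i=\frac{(f+w)t_i}{f-1+t_i}.
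\]
Substitution gives
\[
   \Delta=C\left(\frac{2(f-1)(w+1-t_0)(w+1-t_1)}{K-1}-\frac{(f+w)w(w-1)t_0t_1}{K+w}\right),
\]
where
\[
   C=\frac{d(K-1)a^2}{(1+w)f^2(f-1+da_0)(f-1+da_1)}>0 .
\]
By continuity, this identity also holds if $a_0$ or $a_1$ is zero.

Since $a_i\le1$, we have $t_i\le w+1$. As $0<K-1<K+w$, it suffices to prove
\begin{equation}\label{Eqn:Dagger}
   2(f-1)(w+1-t_0)(w+1-t_1)\ge (f+w)w(w-1)t_0t_1,
\end{equation}
and the left side is nonnegative. We also have $mt_0+et_1=m+e$. An index $i$ is sparse exactly when $t_i\le a_i$, that is, when
\[
   t_i\le\frac{f-1}{f+w-1}.
\]
In particular $t_i\le1$ for a sparse index. Write $p=\min\{e,m\}$ and $q=\max\{e,m\}$, and rename $t_0,t_1$ as $s,t$ so that $ps+qt=p+q$. If $p=q$, choose the names so that the sparse index belongs to $t$ in case (1), and to $s$ in case (2).

In case (1) we have $t\le1$, so $s\ge1$. Also $s\le w+1\le2$, so $qt\ge q-p\ge0$. Hence the right side of \eqref{Eqn:Dagger} is at most zero.

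In case (2) we have $s\le1$, so $t\ge1$. If $s\le0$, the right side is again at most zero. If $s>0$, then $t\le2$, and so
\[
   2(w+1-t)\ge2(w-1)\ge(w-1)t .
\]
Multiplying $s(f+w-1)\le f-1$ by $w+1$ and rearranging gives
\[
   (f-1)(w+1-s)\ge(f+w)ws .
\]
The product of these two inequalities is \eqref{Eqn:Dagger}.
\end{proof}

\begin{Lem}\label{Lem:Ratio}
For $i\ge0$, let $\varrho_i=\mu_{f,i}(a)N(e+i)/N(i)$. Then $\varrho_d\le\max\{1,\varrho_{d-1}\}$.
\end{Lem}
\begin{proof}
We have
\[
   \frac{\varrho_d}{\varrho_{d-1}}=\left(1+\frac{w}{(f+d-1)(f+d+w)}\right)\Big/\left(1+\frac{em}{d(f+d+1)}\right).
\]
Thus $\varrho_d>\varrho_{d-1}$ if and only if
\begin{equation}\label{Eqn:Increase}
   w>em\cdot\frac{f+d-1}{d}\cdot\frac{f+d+w}{f+d+1}.
\end{equation}
This cannot hold if $w\le1$, for then the last factor is at least $w$ and the others are at least $1$. If $w>1$, the right side is nonincreasing in $d$. So if \eqref{Eqn:Increase} holds, the sequence $\varrho_d,\varrho_{d+1},\ldots$ is increasing. Its limit is $1$, whence $\varrho_d\le1$.
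\end{proof}

\begin{Prop}\label{Prop:Product}
Let $A\subset R_e$ and $B\subset R_d$ be subspaces of densities $a$ and $b$, and let $c$ be the density of $AB\subset R_{e+d}$. If $f>0$ and $f\ge e+n-2$, then
\[
   c\ge\mu_{f,d}(a)\,b .
\]
\end{Prop}
\begin{proof}
We use induction on $e+n+d$. By Lemma \ref{Lem:Compress}, we may assume that $A$ and $B$ are nonempty strongly stable sets of monomials. If $e=0$ or $m=0$, then $a=1$ and $c=b$. If $d=0$, then $b=1$ and $c=a$. So let $e,m,d\ge1$. It is enough to treat $f=e+m-1$.

Suppose that $e=m=1$. If $|A|=1$, then $c=b(d+1)/(d+2)=\mu_{1,d}(1/2)\,b$. If $|A|=2$, then $c=(|B|+1)/(d+2)\ge b$. Hence we may assume that $f\ge2$.

Choose a variable $x$ and write $A=A_0\sqcup xA_1$ and $B=B_0\sqcup xB_1$, where $A_0$ and $B_0$ consist of the monomials not divisible by $x$. Let $a_i$ and $b_i$ be the densities of $A_i$ and $B_i$, those with $i=0$ being taken in the ring of the other $m$ variables. Then
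\[
   (e+m)a=ma_0+ea_1,\qquad (d+m)b=mb_0+db_1 .
\]
We claim that either index can be made sparse, in the sense of Lemma \ref{Lem:Numeric}, by a suitable choice of $x$.

Take $x=x_n$. Strong stability gives $\{x_1,\ldots,x_n\}A_1\subset A$. The induction hypothesis, applied to the span of $A_1$ and to $R_1$, gives $a\ge\mu_{f-1,1}(a_1)$.

Take $x=x_1$. For a monomial $x^\alpha$ of degree $e$, put $p_i=\alpha_1+\cdots+\alpha_i$, so that $0\le p_1\le\cdots\le p_m\le e$. The map $x^\alpha\mapsto y_{p_1}\cdots y_{p_m}$ is a bijection onto the monomials of degree $m$ in new variables $y_0,\ldots,y_e$. Let $A^*$ be the image of $A$. The image of $A_0$ is $y_0A_0^*$, where $A_0^*$ is a set of monomials of degree $m-1$ and of density $a_0$. Raising $p_i$ by one corresponds to replacing a factor $x_{i+1}$ by $x_i$, so $A$ is closed under componentwise increase of $(p_1,\ldots,p_m)$. It follows that $\{y_0,\ldots,y_e\}A_0^*\subset A^*$. The induction hypothesis in $k[y_0,\ldots,y_e]$ gives $a\ge\mu_{f-1,1}(a_0)$. This proves the claim.

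Choose $x$ so that Lemma \ref{Lem:Numeric} applies, and use its notation. The monomials of $AB$ not divisible by $x$ form $A_0B_0$, and the others include both $xA_1B$ and $xAB_1$. By induction,
\begin{align}
   Gc&\ge m\mu_0b_0+(e+d)\mu_1b,\label{Eqn:One}\\
   Gc&\ge m\mu_0b_0+(e+d)\mu_2b_1.\label{Eqn:Two}
\end{align}
Put $\omega=d\mu_0/((e+d)\mu_2)$. If $\omega\le1$, add $1-\omega$ times \eqref{Eqn:One} to $\omega$ times \eqref{Eqn:Two}. Using $mb_0+db_1=(m+d)b$ and Lemma \ref{Lem:Numeric}, we get
\[
   Gc\ge\left((m+d)\mu_0+(e+d)\mu_1-\frac{d\mu_0\mu_1}{\mu_2}\right)b\ge G\mu b .
\]
If $\omega>1$, then \eqref{Eqn:Two} gives $Gc\ge(e+d)(m+d)\mu_2b/d$, which says that $|AB|\ge\varrho_{d-1}|B|$. Also $|AB|\ge|B|$. By Lemma \ref{Lem:Ratio}, we have $|AB|\ge\varrho_d|B|$, and this is the assertion.
\end{proof}

\begin{Ex}
Let $n\ge2$, and let $A\subset R_1$ and $B\subset R_d$ consist of the forms not involving $x_n$. Then $a=m/(m+1)$, $b=m/(m+d)$ and $c=m/(m+d+1)$. So equality holds in Proposition \ref{Prop:Product} with $f=m$.
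\end{Ex}

\section{\sc Ranks of Catalecticant Matrices}

In this section $k$ is algebraically closed. For $\varphi\in R_{e+d}^*$, the \emph{catalecticant} $C_{e,d}(\varphi)$ is the bilinear form $(g,g')\mapsto\varphi(gg')$ on $R_e\times R_d$. We will bound the dimension of a family of functionals in terms of the rank of this form, provided that $e<d$.

The tangent spaces of the rank loci are governed by the product of the two kernels; see \cite{IK}. We apply this familiar fact to a sequence of submatrices, revealing $\varphi$ one degree at a time. A similar scan underlies the Berlekamp--Massey--Sakata algorithm \cite{Sa}.

Assume that $m=n-1\ge1$. Let $P=k[x_1,\ldots,x_m]$ and $N'(s)=\dim_kP_s$. Setting $x_n=1$ identifies $R_s$ with the space $V_s$ of polynomials in $P$ of degree at most $s$, compatibly with multiplication. We will often use
\begin{equation}\label{Eqn:Binom}
   N(s-1)=\frac sm N'(s),\qquad N(s)=\frac{s+m}{m}N'(s).
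\end{equation}

Fix an irreducible locally closed set $Z\subset R_D^*=V_D^*$. Its generic point is the $k$-linear map $\psi:V_D\to k(Z)$ sending $g$ to the function $\varphi\mapsto\varphi(g)$.

\begin{Defn}
For $0\le s\le D$, let $L_s$ be the subfield of $k(Z)$ generated over $k$ by $\psi(V_s)$, and let $\delta(s)$ be its transcendence degree over $k$. For $j+l\le D$, let $h(j,l)$ be the rank of the matrix $(\psi(MM'))$, where $M$ and $M'$ run over the monomials of $V_j$ and $V_l$. For $s,j\ge1$, put
\[
   \xi_s=\frac{\delta(s)-\delta(s-1)}{N'(s)},\qquad
   u(j,l)=\frac{h(j,l)-h(j-1,l)}{N'(j)}.
\]
\end{Defn}

Thus $\delta(D)=\dim Z$ and $h(j,l)=h(l,j)$. The number $h(j,D-j)$ is the largest rank of $C_{j,D-j}$ on $Z$.

\begin{Lem}\label{Lem:Slice}
Let $j,l\ge1$, $s=j+l\le D$ and $f=j+m-1$.
\begin{enumerate}
\item We have $0\le u(j,l)\le1$, and $u(j,l)\le u(j,l+1)$ if $s<D$.
\item We have $1-\xi_s\ge\mu_{f,l}\bigl(1-u(j,l)\bigr)\bigl(1-u(l,j)\bigr)$. In particular,
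\[
   \xi_s\le u(j,l)+u(l,j).
\]
\end{enumerate}
\end{Lem}
\begin{proof}
Extend scalars to $L=L_s$, and extend $\psi$ linearly. Let $\tilde A\subset L\otimes V_j$ and $\tilde B\subset L\otimes V_l$ be the left and right kernels of $(g,g')\mapsto\psi(gg')$. Let $A\subset L\otimes P_j$ be the space of degree $j$ parts of elements of $\tilde A$, and define $B\subset L\otimes P_l$ likewise. Then
\[
   \dim A=\bigl(N(j)-h(j,l)\bigr)-\bigl(N(j-1)-h(j-1,l)\bigr).
\]
So $A$ has density $1-u(j,l)$, and similarly $B$ has density $1-u(l,j)$. Over $k(Z)$, the left kernel can only shrink when $l$ increases. This proves (1).

Let $\partial$ be a derivation of $L$ over $L_{s-1}$, acting on polynomials through their coefficients. Let $\psi_\partial$ be the $L$-linear functional on $L\otimes V_s$ with $\psi_\partial(M)=\partial(\psi(M))$ for each monomial $M$. It vanishes on $L\otimes V_{s-1}$, so it is a functional on $L\otimes P_s$. For $g\in\tilde A$ and $g'\in\tilde B$,
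\[
   0=\partial\bigl(\psi(gg')\bigr)=\psi_\partial(gg')+\psi\bigl((\partial g)g'\bigr)+\psi\bigl(g(\partial g')\bigr)=\psi_\partial(gg').
\]
Hence $\psi_\partial$ vanishes on $AB$.

The map $\partial\mapsto\psi_\partial$ is $L$-linear and injective. In any characteristic, the space of derivations of a finitely generated field extension has dimension at least the transcendence degree. Therefore $\delta(s)-\delta(s-1)$ is at most the codimension of $AB$ in $L\otimes P_s$. Now (2) follows from Proposition \ref{Prop:Product}, applied to $L\otimes P$, and from $\mu_{f,l}(a)\ge a$.
\end{proof}

The linear inequality in Lemma \ref{Lem:Slice} will suffice when $l\ge j+2$. For $l=j+1$ we must treat two consecutive degrees together, and here the full strength of Proposition \ref{Prop:Product} is used.

\begin{Lem}\label{Lem:Middle}
Let $j\ge1$, $2j+1\le D$ and $\rho=(j+1)/(j+m)$. Put
\[
   h=h(j,j+1),\qquad h_1=h(j-1,j+1),\qquad h_2=h(j-1,j).
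\]
Then
\[
   \xi_{2j+1}+\rho\,\xi_{2j}\le\frac{(1+\rho)(h-h_1)+\rho(h_1-h_2)}{N'(j)}.
\]
\end{Lem}
\begin{proof}
Let
\[
   a=1-u(j,j+1),\qquad y=u(j,j+1)-u(j,j),\qquad \gamma=(h_1-h_2)/N'(j).
\]
Then $0\le y\le1-a$ and $\gamma\ge0$. Since $\rho=N'(j)/N'(j+1)$, we have
\[
   u(j+1,j)=\frac{h-h(j,j)}{N'(j+1)}=\rho(y+\gamma).
\]
Put $f=j+m-1$, $\mu'=\mu_{f,j}(a)$ and $\mu''=\mu_{f,j+1}(a)$, so that $\mu'\le\mu''\le1$. Lemma \ref{Lem:Slice} gives
\begin{align*}
   1-\xi_{2j}&\ge\mu_{f,j}(a+y)\,(a+y)\ge\mu'(a+y),\\
   1-\xi_{2j+1}&\ge\mu''(1-\rho y-\rho\gamma)\ge\mu''(1-\rho y)-\rho\gamma .
\end{align*}
The expression $\mu''(1-\rho y)+\rho\mu'(a+y)$ is nonincreasing in $y$, so it is at least its value at $y=1-a$. Using $\rho(f+1)=j+1$, we find that this value is
\[
   (1+\rho)a+\rho ja(1-a)\left(\frac1{f+ja}-\frac1{f+(j+1)a}\right)\ge(1+\rho)a .
\]
Hence $\xi_{2j+1}+\rho\xi_{2j}\le(1+\rho)(1-a)+\rho\gamma$, as required.
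\end{proof}

\begin{Thm}\label{Thm:Rank}
Let $0\le e<d$, and let $Z\subset R_{e+d}^*$ be an irreducible locally closed set on which $C_{e,d}$ has rank at most $h$. Then
\[
   \frac{\dim Z}{N(e+d)}\le\frac{h}{N(e)}.
\]
\end{Thm}
\begin{proof}
For $n=1$, either $Z=\{0\}$, or $h\ge1$ and $\dim Z\le1$. So let $m\ge1$ and $D=e+d$. We prove
\begin{equation}\label{Eqn:Claim}
   \delta(j+l)\le\frac{N(j+l)}{N(j)}\,h(j,l)\qquad(0\le j<l,\ j+l\le D)
\end{equation}
by induction on $s=j+l$. If $j=0$, then either $h(0,l)=0$ and $\delta(l)=0$, or $h(0,l)=1$ and $\delta(l)\le N(l)$. So assume that $j\ge1$. By \eqref{Eqn:Binom}, we have to show that
\begin{equation}\label{Eqn:Goal}
   \frac{\delta(s)}{N'(s)}\le\frac{s+m}{j+m}\cdot\frac{h(j,l)}{N'(j)}.
\end{equation}

\emph{Case I: $l\ge j+2$.} The induction hypothesis applies to both $(j-1,l)$ and $(j,l-1)$. Average the two bounds for $\delta(s-1)$ with weights $j/s$ and $l/s$. By \eqref{Eqn:Binom}, this gives
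\[
   \frac{\delta(s-1)}{N'(s)}\le\frac{h(j-1,l)}{N'(j)}+\frac{l\,h(j,l-1)}{mN(j)}.
\]
Since $N'(l)=mN(l-1)/l\ge mN(j)/l$, Lemma \ref{Lem:Slice} gives
\[
   \xi_s\le\frac{h(j,l)-h(j-1,l)}{N'(j)}+\frac{l\bigl(h(j,l)-h(j,l-1)\bigr)}{mN(j)}.
\]
Add these inequalities and use $mN(j)=(j+m)N'(j)$. The result is \eqref{Eqn:Goal}.

\emph{Case II: $l=j+1$.} Let $\rho,h_1,h_2$ be as in Lemma \ref{Lem:Middle}. The induction hypothesis for $(j-1,j)$ and for $(j-1,j+1)$ gives
\[
   \delta(2j)\le N'(2j)\xi_{2j}+\frac{N(2j-1)}{N(j-1)}h_2,\qquad
   \delta(2j)\le\frac{N(2j)}{N(j-1)}h_1 .
\]
Put
\[
   \omega=\frac{\rho N'(2j+1)}{N'(2j)}=\frac{(j+1)(2j+m)}{(j+m)(2j+1)}.
\]
Then $0<\omega\le1$, because $m\ge1$. Average the two bounds with weights $\omega$ and $1-\omega$. By \eqref{Eqn:Binom} and the identity $(1-\omega)(2j+1)=(1-\rho)j$, we obtain
\[
   \frac{\delta(2j)}{N'(s)}\le\rho\,\xi_{2j}+\frac{2\rho h_2+(1-\rho)h_1}{N'(j)}.
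\]
Adding $\xi_{2j+1}$ and applying Lemma \ref{Lem:Middle}, we get
\[
   \frac{\delta(s)}{N'(s)}\le\frac{(1+\rho)h(j,j+1)-\rho(h_1-h_2)}{N'(j)}.
\]
Since $h_1\ge h_2$ and $1+\rho=(s+m)/(j+m)$, this implies \eqref{Eqn:Goal}.

The theorem is the case $(j,l)=(e,d)$ of \eqref{Eqn:Claim}.
\end{proof}

\section{\sc Fr\"{o}berg Sequences and Generic Forms}

We now return to an arbitrary infinite field $k$.

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Fix $D<2\min_id_i$. Forms of degree greater than $D$ may be discarded. Put $e_i=D-d_i$, so that $0\le e_i<d_i$, and let
\[
   q=\max\Bigl\{0,\ N(D)-\sum_iN(e_i)\Bigr\}.
\]
For any forms $F_i\in R_{d_i}$, the space $I_D=\sum_iF_iR_{e_i}$ has codimension at least $q$. Equality is an open condition on the affine space $\AF=\prod_iR_{d_i}$, given by the nonvanishing of some minor. Since $k$ is infinite, it is enough to find one point with equality over the algebraic closure. So assume that $k$ is algebraically closed.

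Consider
\[
   Y=\{(F_1,\ldots,F_r,\varphi)\in\AF\times R_D^*\mid\varphi(F_iR_{e_i})=0\text{ for all }i\}.
\]
Cover $R_D^*$ by finitely many irreducible locally closed sets $Z$ on each of which every $C_{e_i,d_i}$ has a constant rank $h_i$. For $\varphi\in Z$, the equations of $Y$ say that $F_i$ lies in the right kernel of $C_{e_i,d_i}(\varphi)$. So the part of $Y$ over $Z$ has dimension
\[
   \dim\AF+\dim Z-\sum_ih_i .
\]
Let $\tau=\dim Z/N(D)\in[0,1]$. Theorem \ref{Thm:Rank} gives $h_i\ge\tau N(e_i)$ for every $i$, whence
\[
   \dim Z-\sum_ih_i\le\tau\Bigl(N(D)-\sum_iN(e_i)\Bigr)\le q .
\]
Thus $\dim Y\le\dim\AF+q$. The projection $Y\to\AF$ is surjective, and its fiber over $(F_1,\ldots,F_r)$ is the vector space $(R/I)_D^*$. Hence some fiber has dimension at most $q$. This proves the formula.

Finally, for $D<2\min_id_i$, the coefficient of $z^D$ in $\prod_i(1-z^{d_i})/(1-z)^n$ is $N(D)-\sum_iN(D-d_i)$. Once it is nonpositive, $R/I$ vanishes in that degree and in all higher degrees. So $H(R/I,D)$ is the term of degree $D$ in the Fr\"{o}berg sequence.
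\end{proof}

\begin{Coro}\label{Coro:Full}
Let $d=\min_id_i$. Conjecture \ref{Conj:Fr} holds in all degrees if
\begin{equation}\label{Eqn:Full}
   \sum_{i=1}^rN(2d-1-d_i)\ge N(2d-1).
\end{equation}
For forms of equal degree $d$, this condition is
\[
   r\ge\prod_{i=1}^{n-1}\frac{2d-1+i}{d-1+i},
\]
and it is satisfied for every $d$ if $r\ge2^{n-1}$.
\end{Coro}
\begin{proof}
The Hilbert function and the Fr\"{o}berg sequence agree up to degree $2d-1$. By \eqref{Eqn:Full}, both vanish in that degree, and hence in all higher degrees. Each factor in the product is at most $2$.
\end{proof}

\begin{Ex}
For $n=4$ the product is $4(2d+1)/(d+2)$. So the conjecture holds for $r\ge8$ forms of any common degree, and for $r=7$ when $d\le10$. In characteristic zero the cases $r\le5$ are known \cite{St,Wa}. Thus only $r=6$ and $r=7$ remain for forms of equal degree in four variables.
\end{Ex}

We now compare generic ideals with the monomial ideals of \cite{Pa,Pr}. We use the degree reverse lexicographic order with $x_1>\cdots>x_n$, and write $\max M$ for the largest index of a variable dividing $M$. A monomial ideal is \emph{almost reverse lexicographic} if, together with each minimal generator, it contains all larger monomials of the same degree. Such an ideal is strongly stable. By \cite[Proposition 4.6]{Pa}, there is an almost reverse lexicographic ideal $K\subset R$ such that $R/K$ has Hilbert function $|n;d_1,\ldots,d_r|$. For the relation between Lefschetz properties and Betti numbers that underlies the next corollary, see \cite{HW}.

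\begin{Coro}\label{Coro:Gin}
Suppose that $k$ has characteristic zero. Let $I$ be generated by generic forms of degrees $d_1,\ldots,d_r$, and let $K$ be as above. For every $D<2\min_id_i$ and $1\le p\le n$, the ideals $\gin(I)$ and $K$ have the same number of minimal generators $M$ with $\deg M=D$ and $\max M=p$. Consequently
\[
   \beta_{i,i+D}(\gin(I))=\beta_{i,i+D}(K)\qquad\text{for all }i.
\]
If \eqref{Eqn:Full} holds, then all their graded Betti numbers agree.
\end{Coro}
\begin{proof}
For a strongly stable ideal $J$ and $0\le p\le n$, let $H^J_p$ be the Hilbert function of $Q_p=R/(J+(x_{p+1},\ldots,x_n))$. Let $p\ge1$, and let $M\in k[x_1,\ldots,x_p]$ be a monomial with $M\notin J$ and $x_pM\in J$. Then $x_pM$ is a minimal generator, since $x_pM/x_i\in J$ with $i<p$ would force $M\in J$. So the number of minimal generators of degree $D$ with largest variable $x_p$ is the dimension of the kernel of $x_p:(Q_p)_{D-1}\to(Q_p)_D$, namely
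\begin{equation}\label{Eqn:Count}
   H^J_p(D-1)-H^J_p(D)+H^J_{p-1}(D).
\end{equation}

Take $J=K$. If this number is positive, then $K$ contains all monomials of degree $D$ in $x_1,\ldots,x_{p-1}$, so $H^K_{p-1}(D)=0$. Hence in every case
\[
   H^K_{p-1}(D)=\max\{0,\ H^K_p(D)-H^K_p(D-1)\},
\]
and a zero of $H^K_{p-1}$ persists in higher degrees. For a series $T$ with constant term $1$, we have $\bigl|(1-z)|T|\bigr|=|(1-z)T|$. By descending induction, $H^K_p=|p;d_1,\ldots,d_r|$ for every $p$.

The family of ideals $I$ is stable under changes of coordinates. So for generic $I$ we have $\ini(I)=\gin(I)$, and this ideal is strongly stable. For the reverse lexicographic order, taking initial ideals commutes with adding $(x_{p+1},\ldots,x_n)$; see \cite[Chapter 15]{Ei} for these facts. Thus $H_p^{\gin(I)}$ is the Hilbert function of the quotient by generic forms of degrees $d_1,\ldots,d_r$ in $p$ variables. By Theorem \ref{Thm:Main}, it agrees with $H^K_p$ in degrees less than $2\min_id_i$. The first assertion follows from \eqref{Eqn:Count}.

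The second follows from the Eliahou--Kervaire formula \cite{EK}: for a strongly stable ideal $J$, the number $\beta_{i,i+D}(J)$ is the sum of $\binom{\max M-1}{i}$ over the minimal generators $M$ of degree $D$. Under \eqref{Eqn:Full}, both ideals contain all monomials of degree $2\min_id_i-1$, so they have no minimal generators of higher degree.
\end{proof}

\begin{Remk}\label{Remk:Limit}
The hypothesis $e<d$ in Theorem \ref{Thm:Rank} cannot be dropped. For $n\ge2$ and $e=d\ge1$, the locus $\det C_{d,d}=0$ has dimension at least $N(2d)-1$, which exceeds $(N(d)-1)N(2d)/N(d)$. Correspondingly, the formula in Theorem \ref{Thm:Main} fails for two forms of degree $d$ in degree $2d$, because of their Koszul relation. Our dimension count does not take such relations into account. It leaves open the degrees $D\ge2\min_id_i$ when \eqref{Eqn:Full} fails. Likewise, Corollary \ref{Coro:Gin} does not prove the equality $\gin(I)=K$ predicted by Moreno-Soc\'{\i}as.
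\end{Remk}

\end{document}
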